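\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand\RR{{\mathbb R}}\newcommand\CC{{\mathbb C}}
\newcommand\ZZ{{\mathbb Z}}\newcommand\KK{{\mathbb K}}
\newcommand\cK{{\mathcal K}}\newcommand\cO{{\mathcal O}}
\newcommand\lu{{\mathfrak u}}\newcommand\lien{{\mathfrak n}}
\newcommand\vol{\operatorname{vol}}\newcommand\Ad{\operatorname{Ad}}
\newcommand\inv{^{-1}}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newenvironment{proof}{{\noindent\bf Proof.}}{\hfill $\square$\medskip}
\newenvironment{remark}{{\noindent\bf Remark.}}{\medskip}

\begin{document}
\title{H\"older maps to flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $N$ be the group of real or complex unitriangular matrices of size $n$,
that is, the big cell of the manifold of complete flags, with its
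Carnot--Carath\'eodory distance. In 1996, Gromov asked for which exponents
$\alpha$ the continuous maps to such a space can be approximated by
$\alpha$-H\"older maps.

We answer this question for sources of any dimension $k\leq n-1$: the critical
exponent is $2/(k+1)$, whatever $n$ is. For real flags in dimension four, we
answer it for every $k$. We also treat partial flags with equal steps. The
approximating maps are built from iterated cones in residues of the Tits
building.

Finally, a homeomorphism from a Euclidean open set to an open subset of $N$
has H\"older exponent at most $2/n$. Gromov's bound for this problem is
asymptotic to $3/n$.
\end{abstract}

\section{Introduction}

Let $\KK$ be $\RR$ or $\CC$, and let $U_n(\KK)$ be the group of upper
unitriangular matrices of size $n$. The entries just above the diagonal define
a left-invariant distribution on this group, and hence a
Carnot--Carath\'eodory distance $d$. This paper is about H\"older maps with
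values in $(U_n(\KK),d)$.

\bigskip\noindent
{\bf The H\"older mapping problem.}
Let $N$ be a Carnot group and let $k\geq1$. Denote by $\alpha_k(N)$ the
supremum of the numbers $\alpha>0$ with the following property: for every
compact polyhedron $P$ of dimension at most $k$, every continuous map
$P\to N$ is a uniform limit of $\alpha$-H\"older maps $P\to(N,d)$.
The determination of these exponents is part of the H\"older mapping problem
of Gromov \cite[\S0.5]{Gr}.

Its best known variant is the H\"older equivalence problem. It asks for the
supremum $\alpha(N)$ of the H\"older exponents of homeomorphisms $f$ from a
Euclidean open set onto an open subset of $N$. For every $k$, we have
\begin{equation}\label{eq:homeo}
\alpha(N)\leq\alpha_k(N).
\end{equation}
Indeed, after a dilation and a translation, a continuous map $g:P\to N$ takes
its values in the image of $f$, and $f\inv\circ g$ is a limit of piecewise
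linear maps.

\bigskip\noindent
{\bf Known cases.}
If $N$ has step $c$, smooth maps are $1/c$-H\"older. For $U_n(\KK)$ this gives
$\alpha_k\geq 1/(n-1)$. In the other direction, Gromov \cite{Gr} proved that
$\alpha(N)\leq(\dim N-1)/(Q-1)$, where $Q$ is the Hausdorff dimension. For
$U_n(\RR)$ this is asymptotic to $3/n$, and it equals $5/9$ if $n=4$. Further
bounds, which use the smallest weight of the Lie algebra cohomology in each
degree, are explained by Pansu in \cite{Pa}.

For the Heisenberg group $U_3(\RR)$, Z\"ust \cite{Zu} showed that maps of
exponent greater than $2/3$ from a simply connected Riemannian manifold factor
through a tree. Wenger and Young \cite{WY} showed that maps of any exponent
less than $2/3$ are dense. Thus $\alpha_k(U_3(\RR))=2/3$ for $k\geq2$. They
also construct H\"older discs in other Carnot groups. Their work is the closest
to ours.

\bigskip\noindent
{\bf Complete flags.}
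Our main result is the following.

\begin{theo}\label{th:main}
Let $\KK$ be $\RR$ or $\CC$. For $1\leq k\leq n-1$, we have
$$
\alpha_k(U_n(\KK))=\frac2{k+1}.
$$
\end{theo}

The exponent does not depend on $n$, although the step of the group is $n-1$.
It does not come from a lower bound on the Hausdorff dimension of
$k$-dimensional subsets: if $n\geq2k$, the group contains horizontal abelian
subgroups of dimension $k$.

In the first case beyond the Heisenberg group, the restriction on $k$ can be
removed.

\begin{theo}\label{th:four}
We have $\alpha_k(U_4(\RR))=1/2$ for every $k\geq3$.
\end{theo}

\bigskip\noindent
{\bf Partial flags.}
Let $D$ be a nonempty subset of $\{1,\dots,n-1\}$. Cut the matrices into
blocks after the rows and columns indexed by $D$, and let $N_D\subset U_n(\KK)$
consist of the matrices whose diagonal blocks are identity matrices. This
Carnot group is the big cell of a manifold of partial flags. Let $m_j$ be the
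largest number of elements of $D$ among $j$ consecutive integers.

\begin{theo}\label{th:partial}
For every $k\geq1$, we have
$$
\alpha_k(N_D)\geq\frac{k}{m_1+\cdots+m_k}.
$$
For every $p\in D$ and every $k\leq p$, we have
$$
\alpha_k(N_D)\leq\frac{k}{\sum_{j=1}^k\#\bigl(D\cap[p-j+1,\,p]\bigr)}.
$$
In particular, if all the blocks have size $b$ and $k\leq n-b$, then
$$
\alpha_k(N_D)=\frac{k}{\sum_{j=1}^k\lceil j/b\rceil}.
$$
\end{theo}

Theorem~\ref{th:main} is the case $b=1$.

\bigskip\noindent
{\bf The equivalence problem.}
Theorem~\ref{th:main} and inequality~\eqref{eq:homeo} give the following
bound. For $\KK=\RR$ it improves on Gromov's as soon as $n\geq4$.

\begin{coro}\label{cor:homeo}
We have $\alpha(U_n(\KK))\leq2/n$.
\end{coro}

Proposition~\ref{prop:types} extends it to other root systems, with the
Coxeter number in place of $n$. We do not construct homeomorphisms, and so we
do not settle the equivalence problem. We also leave open the value of
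$\alpha_k(U_n(\KK))$ for $k\geq n$, outside the cases above.

\bigskip\noindent
{\bf The method.}
A cone under dilations in a group of step $c$ adds $c$ to the exponent which
governs the growth of volume under dilations. Such cones were used by Pittet
\cite{Pi} to fill loops. Our main point is that, in $U_n(\KK)$, the cone which
creates the $j$-th dimension can always be taken in a subgroup of step at most
$j$. This rests on the connectivity of the complex of subspaces transverse to
a flag, due to Abels and Abramenko \cite{AA}. It produces $j$-cells whose
volume grows at most like $t^{1+2+\cdots+j}$.

Equivariant cell structures with controlled volume growth were used by Young
\cite{Yo} for filling inequalities, and iterated in \cite{WY} to build
H\"older maps. To pass from volumes to H\"older exponents in all dimensions,
we use a self-map modelled on the fitted maps of Shub and Sullivan \cite{SS},
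and Shub's construction of a semiconjugacy to an expanding map \cite{Sh}.
Spreading the preimages of a cell evenly, in order to reduce a Lipschitz
constant, is a familiar device in quantitative topology (see \cite{BGM}).

\tableofcontents

\section{Weights and upper bounds}

\subsection{Notation}

Fix $n$ and $D$, and write $U=U_n(\KK)$ and $N=N_D$. The {\it weight} of the
position $(i,j)$, where $i<j$, is
$$
w_{ij}=\#\bigl(D\cap[i,\,j-1]\bigr).
$$
The Lie algebra $\lien$ of $N$ is spanned by the positions of positive weight.
It is graded by the weight and generated in weight one. The dilation
$\delta_t$ multiplies the entry $(i,j)$ by $t^{w_{ij}}$. It is an automorphism
of $N$ which multiplies the left-invariant Carnot--Carath\'eodory distance $d$
by $t$. By compactness of the unit sphere,
\begin{equation}\label{eq:box}
|g_{ij}|\leq C\,d(e,g)^{w_{ij}}\qquad(g\in N,\ w_{ij}>0).
\end{equation}

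We also fix a left-invariant Riemannian metric on $N$. For maps to $N$, the
word {\it H\"older} refers to $d$, whereas the word {\it Lipschitz} refers to
the Riemannian metric. If $f$ is a Lipschitz map from a $j$-simplex to $N$,
then $\vol_j(f)$ is the integral of its Riemannian Jacobian.

\subsection{A determinant estimate}

Fix $p\in D$ and $k\leq p$, and set $h=\sum_{j=1}^kw_{p-j+1,\,p+1}$. Consider
the map
$$
\pi:N\longrightarrow\KK^k,\qquad
g\longmapsto(g_{p-k+1,\,p+1},\dots,g_{p,\,p+1}).
$$
It has a continuous section $\iota$, obtained by setting the other entries
above the diagonal equal to zero.

\begin{lemma}\label{lem:det}
If $g_0,\dots,g_k\in N$ satisfy $d(g_0,g_i)\leq r$ for all $i$, then
$$
\bigl|\det\bigl(\pi(g_1)-\pi(g_0),\dots,\pi(g_k)-\pi(g_0)\bigr)\bigr|
\leq Cr^h.
$$
\end{lemma}

\begin{proof}
Let $A_g$ be the submatrix of $g$ whose rows and columns are indexed by
$[p-k+1,p]$. Then $\pi(gg')=A_g\pi(g')+\pi(g)$ and $\det A_g=1$. We may
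therefore assume that $g_0=e$. It remains to apply \eqref{eq:box} to each row
of the determinant.
\end{proof}

\begin{prop}\label{prop:upper}
We have $\alpha_k(N)\leq k/h$.
\end{prop}

\begin{proof}
Let $P\subset\KK^k$ be the cube $[-1,1]^k$ if $\KK=\RR$, and the torus
$\{|z_1|=\cdots=|z_k|=1\}$ if $\KK=\CC$. Let $\alpha>k/h$ and assume that
$\iota_{|P}$ is a uniform limit of $\alpha$-H\"older maps. Then some
$\alpha$-H\"older map $f:P\to N$ satisfies $\|\pi f(z)-z\|_\infty<1/4$ on $P$.

Subdivide $P$ into $O(m^k)$ simplices of diameter $O(1/m)$, using the angular
coordinates in the case of the torus. Let $u_m:P\to\KK^k$ be affine on each
simplex and equal to $\pi f$ at the vertices. For $m$ large,
$\|u_m(z)-z\|_\infty<1/2$. By Lemma~\ref{lem:det},
\begin{equation}\label{eq:small}
\int_P|u_m^*(dz_1\wedge\cdots\wedge dz_k)|=O(m^{k-\alpha h})\longrightarrow0.
\end{equation}

If $\KK=\RR$, Brouwer's theorem shows that the image of $u_m$ contains
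$[-1/2,1/2]^k$. This contradicts \eqref{eq:small}.

If $\KK=\CC$, the map $u_m$ is homotopic in $(\CC^*)^k$ to the inclusion of
$P$. Hence
$$
\int_Pu_m^*\Bigl(\frac{dz_1\wedge\cdots\wedge dz_k}{z_1\cdots z_k}\Bigr)
$$
is a nonzero number independent of $m$. Since $|z_1\cdots z_k|\geq2^{-k}$ on
the image of $u_m$, this contradicts \eqref{eq:small} as well.
\end{proof}

\begin{remark}
For complete flags, $h=k(k+1)/2$. By Kostant's theorem \cite{Ko}, this is the
largest weight in the cohomology of $\lien$ in degree $k$.
\end{remark}

\subsection{Other root systems}

\begin{prop}\label{prop:types}
Let $N^+$ be a maximal unipotent subgroup of a split real simple group of type
$A$, $B$, $C$, $D$, $E_6$ or $E_7$, graded by the height of the roots. If
${\bf h}$ is the Coxeter number, then $\alpha(N^+)\leq2/{\bf h}$.
\end{prop}

\begin{proof}
In these types, some simple root $\beta_0$ has coefficient one in the highest
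root $\theta$. Let $S$ be the set of positive roots whose support contains
$\beta_0$, and let $k=\#S$. Let $w$ be the longest element of the Weyl group
generated by the other simple reflections. It permutes $S$, sends $\beta_0$ to
$\theta$, and sends each other simple root to the opposite of a simple root.
Hence, for $\beta\in S$, the heights of $\beta$ and $w\beta$ add up to
$1+{\rm ht}(\theta)={\bf h}$. The sum of the heights over $S$ is therefore
$k{\bf h}/2$.

Let $H\subset N^+$ be the subgroup corresponding to the positive roots outside
$S$. The quotient $N^+/H\simeq\RR^k$ carries an invariant measure, which the
dilation of ratio $r$ multiplies by $r^{k{\bf h}/2}$. So the image in $N^+/H$
of any ball of radius $r$ has measure $Cr^{k{\bf h}/2}$. If $\alpha>2/{\bf h}$,
it follows that an $\alpha$-H\"older image of a $k$-cube projects onto a null
set. By Brouwer's theorem, such maps cannot approximate a section of
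$N^+\to N^+/H$ over a cube. We conclude by \eqref{eq:homeo}.
\end{proof}

\section{A complex of cones}

In this section, a space is $(-1)$-connected if it is nonempty. Simplicial
complexes may be infinite and carry the weak topology.

\subsection{Residues}

For $J\subset\{1,\dots,n-1\}$, let $U_J$ be the subgroup of $U$ formed by the
matrices whose entry $(i,j)$, for $i<j$, vanishes unless
$[i,j-1]\subset J$. Its Lie algebra is denoted by $\lu_J$. A coset $xU_J$ is
called a {\it residue of rank $\#J$}. A nonempty intersection of residues is a
residue.

The following lemma is a special case of results of Abels and Abramenko
\cite{AA}. Over an infinite field its proof is short, and we include it.

\begin{lemma}\label{lem:nerve}
Let $Y$ be a residue of rank $r\geq1$. The nerve of the covering of $Y$ by its
residues of rank $r-1$ is $(r-2)$-connected.
\end{lemma}

\begin{proof}
The group $U_J$ is a product of unitriangular groups, and its nerve is the
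join of their nerves. Hence we may assume that $Y=U$ and $r=n-1$.

Let $E_i$ be the span of the first $i$ basis vectors of $\KK^n$. Call a proper
nonzero subspace $V$ {\it transverse} if $V\oplus E_{n-\dim V}=\KK^n$. The
group $U$ acts simply transitively on the complete flags of transverse
subspaces. The residues of rank $n-2$ correspond to the sets of flags
containing a given transverse subspace. Moreover, any chain of transverse
subspaces extends to such a flag. Thus the nerve is the order complex $\cO_n$
of the set of transverse subspaces.

We prove by induction that $\cO_n$ is $(n-3)$-connected. This is clear for
$n=2$. Let $n\geq3$, and let $\cO'$ be the subcomplex spanned by the vertices
which are not hyperplanes. The link of a hyperplane $V$ consists of the
subspaces of $V$ transverse to the flag $(V\cap E_i)$. It is isomorphic to
$\cO_{n-1}$, and so it is $(n-4)$-connected. Since $\cO_n$ is obtained from
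$\cO'$ by coning these links, the pair $(\cO_n,\cO')$ is $(n-3)$-connected.

A sphere of dimension at most $n-3$ in $\cO_n$ can therefore be deformed into
a finite subcomplex $Z$ of $\cO'$. Choose a line $\ell$ which lies neither in
$E_{n-1}$ nor in any of the hyperplanes $V+E_{n-1-\dim V}$, for $V$ a vertex
of $Z$. Then $\ell$ and the subspaces $V+\ell$ are transverse. The inclusions
$V\subset V+\ell\supset\ell$ contract $Z$ in $\cO_n$.
\end{proof}

\subsection{The filtered complex}

Consider the triples $v=(x,J,l)$, where $x\in U$,
$J\subset\{1,\dots,n-1\}$, and $l$ is an integer such that $l\geq\#J$. The
residue $xU_J$ is the {\it support} of $v$, and $l$ is its {\it level}. Write
$v<v'$ if the level of $v$ is less than that of $v'$ and the support of $v$ is
contained in that of $v'$.

For a residue $Y$, let $\cK_j(Y)$ be the order complex of the set of triples
of level at most $j$ whose support is contained in $Y$. Set $\cK_j=\cK_j(U)$.
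This complex has dimension at most $j$, and $U$ acts on it by left
multiplication on the component $x$.

\begin{lemma}\label{lem:conn}
For every $j\geq0$ and every residue $Y$, the complex $\cK_j(Y)$ is
$(j-1)$-connected.
\end{lemma}

\begin{proof}
We use induction on $j$ and then on the rank $r$ of $Y$. The case $j=0$ is
clear.

Assume first that $r\leq j$. One obtains $\cK_j(Y)$ from $\cK_{j-1}(Y)$ by
attaching, for each vertex of level $j$ and support $Y'$, a cone over
$\cK_{j-1}(Y')$. For one of these vertices, $Y'=Y$, and its cone contains all
of $\cK_{j-1}(Y)$. Collapsing this cone shows that $\cK_j(Y)$ is homotopy
equivalent to a wedge of suspensions of $(j-2)$-connected complexes. Hence it
is $(j-1)$-connected.

Assume now that $r>j$. The support of the largest vertex of a simplex has rank
at most $j$. Thus $\cK_j(Y)$ is covered by the complexes $\cK_j(Y')$, where
$Y'$ runs over the residues of rank $r-1$ in $Y$. Each simplex belongs to at
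most $r$ of them. A family of these complexes has a common point if and only
if the corresponding residues do. Its intersection is then $\cK_j(Y'')$, where
$Y''$ is the intersection of the residues, and it is $(j-1)$-connected by
induction.

By the nerve theorem \cite{Bj}, a complex with such a covering is
$(j-1)$-connected as soon as the nerve is. Since $r-2\geq j-1$,
Lemma~\ref{lem:nerve} ends the proof.
\end{proof}

\subsection{Volumes of the cones}

Let $\Delta_t$ be the endomorphism of $U$ which multiplies the entry $(i,j)$
by $t^{j-i}$. It preserves each $U_J$, and $\Delta_0$ is constant. We define a
map $\Psi$ from the union of the $\cK_j$ to $U$, by induction on the dimension
of the simplices. On a vertex, $\Psi(x,J,l)=x$. If a simplex has largest
vertex $v=(x,J,l)$ and $z$ belongs to the opposite face, set
\begin{equation}\label{eq:cone}
\Psi\bigl((1-t)v+tz\bigr)=x\,\Delta_t\bigl(x\inv\Psi(z)\bigr)
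\qquad(0\leq t\leq1).
\end{equation}
These formulas agree on common faces, and $\Psi$ is $U$-equivariant. It maps
each simplex into the support of its largest vertex. The right-hand side of
\eqref{eq:cone} has the form $x+t\,q(t,\Psi(z))$, where $q$ is polynomial.
Hence $\Psi$ is Lipschitz on each closed simplex and smooth on each open
simplex.

Let $\kappa(g)$ denote the block diagonal part of $g\in U$, and set
$$
\Phi=\Psi\cdot\kappa(\Psi)\inv.
$$
This map takes its values in $N$ and is $N$-equivariant. For complete flags,
$\Phi=\Psi$.

\begin{lemma}\label{lem:vol}
For every $j$-simplex $\tau$ of $\cK_j$, there is a constant $C_\tau$ such
that
$$
\vol_j(\delta_R\circ\Phi_{|\tau})\leq C_\tau R^{m_1+\cdots+m_j}
\qquad(R\geq1).
$$
\end{lemma}

\begin{proof}
The vertices of $\tau$ have levels $0,1,\dots,j$. Write them $(x_i,J_i,i)$, so
that $\#J_i\leq i$. Iterating \eqref{eq:cone} gives coordinates
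$(t_1,\dots,t_j)\in(0,1)^j$ on the interior of $\tau$, in which $\Psi$ is
polynomial.

We claim that $\xi_i=\Psi\inv\,\partial\Psi/\partial t_i$ belongs to
$\lu_{J_i}$. For $i=j$, this holds because $\Psi(\tau)\subset x_jU_{J_j}$. For
$i<j$, the vector $\xi_i$ is the image under $\Delta_{t_j}$ of the analogous
vector for the face opposite to the largest vertex. The claim follows by
induction on $j$.

A position occurring in $\lu_{J_i}$ corresponds to an interval of at most $i$
integers, so its weight is at most $m_i$. Moreover
$$
\Phi\inv\,\partial\Phi/\partial t_i=\Ad(\kappa(\Psi))(\xi_i-\xi_i^0),
$$
where $\xi_i^0$ is the block diagonal part of $\xi_i$, and
$\Ad(\kappa(\Psi))$ preserves the grading. Therefore the $i$-th partial
derivative of $\delta_R\circ\Phi$ has Riemannian norm $O(R^{m_i})$, uniformly
on $(0,1)^j$. The Jacobian is at most the product of these norms.
\end{proof}

\section{From volumes to H\"older maps}

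\subsection{The statement}

\begin{prop}\label{prop:lower}
Let $k\geq1$ and $s\geq1$. Assume that, for $1\leq j\leq k$, every $j$-simplex
$\tau$ of $\cK_j$ satisfies
$$
\vol_j(\delta_R\circ\Phi_{|\tau})=O(R^{sj})\qquad(R\to\infty).
$$
Then $\alpha_k(N)\geq1/s$.
\end{prop}

The proof occupies this section. The letter $R$ denotes an integer at least
$2$. The constants denoted by $C$ do not depend on $R$, whereas those denoted
by $C_R$ may.

\subsection{An equivariant skeleton}

Let $\Gamma$ be the cocompact lattice of $N$ formed by the matrices with
entries in $\ZZ$ if $\KK=\RR$, and in $\ZZ[\sqrt{-1}]$ if $\KK=\CC$. Fix a
smooth proper function $\rho:N\to[0,\infty)$. Choose $A$ such that, for every
$x\in N$, some $\gamma\in\Gamma$ satisfies $\rho(\gamma\inv x)\leq A$. Set
$\Omega=\{\rho\leq A+2\}$.

Let $X$ be the simplicial complex with vertex set $\Gamma$ whose simplices are
the sets $\{\gamma_0,\dots,\gamma_j\}$ such that $j\leq k$ and
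$\gamma_0\Omega\cap\cdots\cap\gamma_j\Omega\neq\emptyset$. It is locally
finite, and $\Gamma$ acts on it cocompactly. We give it the path metric for
which the simplices are standard Euclidean simplices.

Let $\Gamma'$ be a principal congruence subgroup of $\Gamma$ which meets the
compact set $\Omega\Omega\inv$ only in $e$. It is normal, of finite index, and
stable under $\delta_R$. Furthermore
\begin{equation}\label{eq:colours}
\gamma\neq\gamma'\ \text{ and }\ \gamma\Omega\cap\gamma'\Omega\neq\emptyset
\quad\Longrightarrow\quad\gamma\Gamma'\neq\gamma'\Gamma'.
\end{equation}
In particular, $\Gamma'$ acts freely on the set of simplices of $X$, with
finitely many orbits.

By Lemma~\ref{lem:conn}, there is a $\Gamma'$-equivariant piecewise linear map
$\psi:X\to\cK_k$ which sends the $j$-skeleton $X^{(j)}$ into $\cK_j$, for each
$j$. Indeed, the image of the boundary of a $j$-simplex is null-homotopic in
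$\cK_j$. Relative simplicial approximation extends $\psi$ to one simplex in
each orbit, and equivariance extends it to the others.

Set $\varphi=\Phi\circ\psi:X\to N$. This map does not depend on $R$. It is
$\Gamma'$-equivariant, Lipschitz, and smooth on the open simplices of a
subdivision of $X$. By the assumption of the proposition, every $j$-simplex
$\sigma$ of $X$ satisfies
\begin{equation}\label{eq:volphi}
\vol_j(\delta_R\circ\varphi_{|\sigma})\leq CR^{sj}.
\end{equation}

\subsection{General position}

Fix $R$ and write $f=\delta_R\circ\varphi$. We project $f$ back to $X$, with
an averaging argument in the spirit of the Federer--Fleming deformation
theorem. Given $c\in[0,1]^{\Gamma/\Gamma'}$, set, for $z\in X$,
$$
\lambda_\gamma(z)=\rho(\gamma\inv f(z))+c_{\gamma\Gamma'},\qquad
\mu(z)=\min_{\gamma\in\Gamma}\lambda_\gamma(z),\qquad
I(z)=\{\gamma:\lambda_\gamma(z)=\mu(z)\}.
$$
Since $\mu\leq A+1$, the inequality $\lambda_\gamma(z)\leq\mu(z)+1$ implies
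$f(z)\in\gamma\Omega$. For $\eta\in\Gamma'$, we have
$\lambda_{\delta_R(\eta)\gamma}(\eta z)=\lambda_\gamma(z)$.

\begin{lemma}\label{lem:generic}
One can choose $c$ so that the following holds for every $j$ and every
$j$-simplex $\sigma$ of $X$.
\begin{enumerate}
\item We have $\#I(z)\leq j+1$ on $\sigma$.
\item The set $T_\sigma=\{z\in\sigma:\#I(z)=j+1\}$ lies in the interior of
$\sigma$ and has at most $CR^{sj}$ elements.
\item If $z\in T_\sigma$ and $I(z)=\{\gamma_0,\dots,\gamma_j\}$, the functions
$y_i=\lambda_{\gamma_i}-\lambda_{\gamma_0}$, for $1\leq i\leq j$, are smooth
coordinates on $\sigma$ near $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $c$ uniformly at random. Let $\gamma_0,\dots,\gamma_l$ be distinct
elements of $\Gamma$ such that
$E=\sigma\cap f\inv(\gamma_0\Omega\cap\cdots\cap\gamma_l\Omega)$ is nonempty.
There are finitely many such tuples. Consider the Lipschitz map
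$$
u:\sigma\longrightarrow\RR^l,\qquad
u_i=\rho(\gamma_i\inv f)-\rho(\gamma_0\inv f).
$$
If $I(z)$ contains all the $\gamma_i$, then $z\in E$ and $u(z)=\omega$, where
$\omega_i=c_{\gamma_0\Gamma'}-c_{\gamma_i\Gamma'}$. By \eqref{eq:colours}, the
random vector $\omega$ has a density bounded by $1$.

If $l=j+1$, the set $u(\sigma)$ is null. So the first assertion holds almost
surely. This also proves the lemma for $j=0$.

Let $l=j\geq1$. Almost surely, $u$ does not take the value $\omega$ on the
$(j-1)$-skeleton of the subdivision of $\sigma$. By Sard's theorem, $\omega$
is almost surely a regular value elsewhere. This gives the third assertion and
shows that $T_\sigma$ avoids $\partial\sigma$.

By the area formula, the expected cardinality of $E\cap u\inv(\omega)$ is at
most the integral of the Jacobian of $u$ over $E$. Since $d\rho$ is bounded on
$\Omega$, this is at most $C\vol_j(f_{|E})$. A point of $\sigma$ belongs to
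at most $C$ of the sets $E$. Hence, by \eqref{eq:volphi}, the expectation of
$R^{-sj}\#T_\sigma$ is at most $C$. We sum over representatives of the orbits
of simplices and apply Markov's inequality.
\end{proof}

\subsection{A self-map of the skeleton}

\begin{lemma}\label{lem:F}
There are a number $L=CR^s>1$ and a Lipschitz map $F:X\to X$ such that:
\begin{enumerate}
\item $F(\eta z)=\delta_R(\eta)F(z)$ for every $\eta\in\Gamma'$;
\item for every $m\geq0$, the iterate $F^m$ is $C_RL^m$-Lipschitz, where $C_R$
does not depend on $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $c$ as in Lemma~\ref{lem:generic}. For $0<\varepsilon<1$, let $F_0(z)$ be
the point whose barycentric coordinates are proportional to the numbers
$$
\max\bigl(0,\ \varepsilon+\mu(z)-\lambda_\gamma(z)\bigr)
\qquad(\gamma\in\Gamma).
$$
If $\varepsilon$ is small, compactness and the first assertion of
Lemma~\ref{lem:generic} show that at most $j+1$ of these numbers are nonzero
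at any point of $X^{(j)}$. Thus $F_0$ is a Lipschitz self-map of $X$ which
preserves the skeleta. It has the required equivariance.

Let $\sigma$ be a $j$-simplex, with $j\geq1$. As $\varepsilon$ tends to zero,
the set of points of $\sigma$ which are not mapped to $X^{(j-1)}$ shrinks to
$T_\sigma$. On a neighbourhood of $z\in T_\sigma$ independent of
$\varepsilon$, we have $F_0=\Pi(y/\varepsilon)$. Here $y$ denotes the
coordinates of Lemma~\ref{lem:generic}, and $\Pi(y)$ is the point of the
simplex $I(z)$ whose coordinates are proportional to
$$
\max\Bigl(0,\ 1+\min_{0\leq l\leq j}y_l-y_i\Bigr)\qquad(0\leq i\leq j),
$$
with $y_0=0$. The Lipschitz constant of $\Pi$ only depends on $j$. Moreover,
$\Pi(y)$ lies in the boundary of the simplex if $|y|\geq\sqrt j$.

Fix $\varepsilon$ small enough for all the simplices. Then the sets
$B_z=\{|y|\leq\varepsilon\sqrt j\}$, for $z\in T_\sigma$, are disjoint smooth
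balls in the interior of $\sigma$. The map $F_0$ sends the complement of their
interiors into $X^{(j-1)}$.

\medskip
Since $\#T_\sigma\leq CR^{sj}$, the interior of $\sigma$ contains disjoint
Euclidean balls $B'_z$, for $z\in T_\sigma$, of radius at least
$C\inv R^{-s}$. By the disc theorem, there is a diffeomorphism $a_\sigma$ of
$\sigma$, equal to the identity near $\partial\sigma$, such that
$a_\sigma(B'_z)=B_z$ and $y\circ a_\sigma$ is a similarity on $B'_z$. For this
we choose similarities with the appropriate orientation and, if $j=1$, we put
the intervals $B'_z$ in the same order as the intervals $B_z$.

We assemble the $a_\sigma$ into a $\Gamma'$-equivariant Lipschitz map
$a:X\to X$ which preserves each simplex. Assume that $a$ is defined on
$\partial\sigma$. The linear homotopy from $a$ to the identity stays in
$\partial\sigma$. Take a thin collar of $\partial\sigma$ which avoids the
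support of $a_\sigma$ and all the balls, and use this homotopy to extend $a$
to a self-map of the collar. On the rest of $\sigma$, set $a=a_\sigma$.

Let $F=F_0\circ a$. It preserves the skeleta. It is $L$-Lipschitz on each ball
$B'_z$, with $L=CR^s$, and it maps the complement in $\sigma$ of the interiors
of these balls into $X^{(j-1)}$. Let $\Lambda\geq1$ be a global Lipschitz
constant for $F$. We need no control on the dependence of $\Lambda$ on $R$.

\medskip
Let $\zeta$ be a Lipschitz path in $X$, and set $\zeta_i=F^i\circ\zeta$ for
$0\leq i\leq m$. For almost every $t$, each $\zeta_i$ has a metric derivative
at $t$, and $t$ is a density point of the set of times at which $\zeta_i$ lies
in the same open simplex as $\zeta_i(t)$. Let $j_i$ be the dimension of this
simplex. Then $k\geq j_0\geq j_1\geq\cdots$.

If $j_{i+1}=j_i\geq1$, the point $\zeta_i(t)$ is interior to one of the balls
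$B'_z$. In this case the speed of $\zeta_{i+1}$ at $t$ is at most $L$ times
that of $\zeta_i$. If $j_i=0$, both speeds vanish. For the other values of
$i$, of which there are at most $k$, the speed is multiplied by at most
$\Lambda$. Hence $F^m$ is $\Lambda^kL^m$-Lipschitz.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lower}}

The function $z\mapsto d(\varphi F(z),\delta_R\varphi(z))$ is continuous and
$\Gamma'$-invariant, hence bounded. Therefore the maps
$$
H_m=\delta_R^{-m}\circ\varphi\circ F^m:X\longrightarrow N
$$
satisfy $d(H_{m+1},H_m)\leq C_RR^{-m}$. They converge uniformly to a
$\Gamma'$-equivariant map $H$, and $d(H,H_m)\leq C_RR^{-m}$.

Let $z$ and $z'$ be points of $X$ at distance at most $L^{-m}$. By
Lemma~\ref{lem:F}, the distance between $F^m(z)$ and $F^m(z')$ is at most
$C_R$. By equivariance and cocompactness, the $d$-distance between their
images under $\varphi$ is bounded as well. It follows that
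$$
d(H(z),H(z'))\leq C_RR^{-m}.
$$
Thus $H$ is locally H\"older, with exponent
$$
\beta=\frac{\log R}{\log L}=\frac{\log R}{s\log R+\log C}.
$$

Let now $g:P\to N$ be a continuous map from a compact polyhedron of dimension
at most $k$, and let $t>0$. Triangulate $P$ and choose, for each vertex $v$,
an element $\gamma_v\in\Gamma$ such that
$\rho(\gamma_v\inv\delta_tg(v))\leq A$. If the triangulation is fine enough,
$\delta_tg$ maps every simplex containing $v$ into $\gamma_v\Omega$. Then
$v\mapsto\gamma_v$ extends to a simplicial map $g_t:P\to X$.

On a simplex containing $v$, both $H\circ g_t$ and $\delta_t\circ g$ stay
within distance $C_R$ of $\gamma_v$, and this constant does not depend on $t$.
So the $\beta$-H\"older map $\delta_t\inv\circ H\circ g_t$ is within $C_R/t$
of $g$. Letting $t$ tend to infinity, we get $\alpha_k(N)\geq\beta$. Finally,
$\beta$ tends to $1/s$ when $R$ tends to infinity. \hfill$\square$

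\section{Proofs of the theorems}

\noindent{\bf Proof of Theorem~\ref{th:partial}.}
The sequence $(m_j)$ is nondecreasing. Set $s=(m_1+\cdots+m_k)/k$. Then
$m_1+\cdots+m_j\leq sj$ for $j\leq k$, and the lower bound follows from
Lemma~\ref{lem:vol} and Proposition~\ref{prop:lower}. The upper bound is
Proposition~\ref{prop:upper}.

If $D=\{b,2b,\dots,n-b\}$ and $p=n-b$, then for $j\leq p$ we have
$$
m_j=\#\bigl(D\cap[p-j+1,\,p]\bigr)=\lceil j/b\rceil,
$$
so the two bounds coincide. \hfill$\square$

\bigskip
\noindent{\bf Proof of Theorem~\ref{th:main}.}
Take $b=1$ in Theorem~\ref{th:partial}. \hfill$\square$

\bigskip
\noindent{\bf Proof of Theorem~\ref{th:four}.}
The sequence $(\alpha_k)$ is nonincreasing, so Theorem~\ref{th:main} gives
$\alpha_k(U_4(\RR))\leq1/2$ for $k\geq3$. Conversely, we check the assumption
of Proposition~\ref{prop:lower} with $s=2$.

For $j=1,2,3$, Lemma~\ref{lem:vol} gives the volume exponents $1,3,6$. The
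weights of the six positions in $U_4(\RR)$ are $3,2,2,1,1,1$. Hence $\delta_R$
multiplies the volume of any Lipschitz simplex of dimension $4$, $5$ or $6$ by
at most $R^8$, $R^9$ or $R^{10}$, respectively. In dimensions greater than
$6$, the volumes vanish. In every dimension $j$, the exponent is thus at most
$2j$. \hfill$\square$

\end{document}
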